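\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\wO}{\widetilde{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\simi}{sim}

\title{Adversarially Robust Approximate Nearest Neighbor Search\\ at the Oblivious Cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
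We consider Approximate Nearest Neighbor (ANN) search when an adversary picks $n$ points in dimension $d$ and then asks $Q$ adaptive queries. Andoni, Haris, Kelman and Onak solved this problem with space $\wO(\sqrt Q\,n^{1+\beta})$ and query time $\wO(dn^\beta)$, where $\beta$ can be far larger than the exponent $\rho$ of Locality-Sensitive Hashing (LSH).

We show that adaptivity costs only polylogarithmic factors. Every LSH family yields a robust data structure with space $\wO(n^{1+\rho})$, apart from the points and the hash functions, and query time $\wO(d+n^\rho)$. The dataset is arbitrary, and the dependence on $Q$ is polylogarithmic. In Hamming and Euclidean space we also attain the data-dependent exponents $\frac1{2c-1}$ and $\frac1{2c^2-1}$, and the whole time--space trade-off through them, up to an arbitrarily small constant in the exponent.

The algorithm rests on a dichotomy. A query that meets many valid points in its buckets can be served by heavily subsampled tables, and we can afford enough of those to cover every possible query. A query that meets few can be given an answer that does not depend on the tables used to find it.
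\end{abstract}

\tableofcontents

\section{Introduction}
The usual analysis of a randomized data structure treats the queries as \textbf{oblivious}, that is, as fixed before any coins are tossed. An \textbf{adaptive adversary} reads each answer before choosing the next query, and may learn enough about the coins to cause an error. Search problems are especially exposed, since the answer is an item of the dataset and cannot be masked with noise. We study the following search problem.

\begin{definition}[The $(c,r)$-ANN problem]
Let $S$ be a set of $n$ points in a metric space $(\cM,\|\cdot\|)$, let $r>0$ and $c>1$, and write $B_S(q,t)=\{x\in S:\|x-q\|\le t\}$. A correct answer to a query $q\in\cM$ is any point of $B_S(q,cr)$. The answer $\perp$ is also correct when $B_S(q,r)=\emptyset$.
\end{definition}

For oblivious queries, LSH gives space $\wO(n^{1+\rho})$ and query time $\wO(dn^\rho)$ \citep{IM98}, and sketching lowers the time to $\wO(d+n^\rho)$ \citep{DKT17,Chr17}. Adaptive queries can break LSH \citep{KMS24}. The best robust algorithm for arbitrary high-dimensional datasets is due to \citet{AHKO26}. It uses space $\wO(\sqrt Q\,n^{1+\beta})$ and query time $\wO(dn^\beta)$, where
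\[
\beta=\min_{k\in\mathbb Z_{\ge1}}\max\{\rho(c^{1/k}),1/k\}.
\]
In Hamming space $\beta=\Theta(\log\log c/\log c)$, while the oblivious exponent is $\frac1{2c-1}$. One can keep the exponent $\rho$ by storing $\wO(d)$ copies of the data structure \citep{CN24,BDF24,AHKO26}, but this multiplies the space by $d$. We therefore ask:
\begin{center}
\textit{Must robust ANN be polynomially more expensive than oblivious ANN?}
\end{center}
We show that it need not be.

\subsection{Roadmap and Discussion}
Two known defenses against adaptivity are our starting point. A \emph{for-all} structure works for every query at once and has nothing to hide, but its union bound calls for about $d$ copies. A \emph{canonical} structure returns answers that do not depend on its stored coins, so one copy suffices, but it slows down when many points lie just outside the radius $r$.

These weaknesses arise on opposite kinds of queries. Suppose that the LSH buckets of $q$ hold more than $d$ valid entries. Then a copy that keeps each entry with probability $1/d$ is still likely to find one, and $d$ such copies take the space of a single full copy. Suppose instead that the buckets hold at most $d$ valid entries. Then we can read them all and choose an answer canonically.

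We call the subsampled copies \emph{scouts} and the full copies \emph{reporters}. The algorithm never has to estimate which case it is in. It tries a few scouts and turns to the reporters only if they all fail, so the choice between the two reveals nothing about the reporters.

Section~\ref{sec:select} gives the canonical choice and Section~\ref{sec:reduction} proves robustness. Sections~\ref{sec:pairs} and~\ref{sec:blackbox} construct scouts and reporters.

\subsection{Our Results and Techniques}
The \emph{index} of a data structure is its memory apart from the dataset and the descriptions of its hash functions. The notation $\wO$ hides factors polynomial in $\log(ndQ/\delta)$, where $\delta$ is the failure probability. For an LSH family with collision probabilities $p_1>p_2$, it also hides factors polynomial in $1/p_2$ and $1/(p_1-p_2)$, which are usually constants.

\paragraph{Robustness for Every LSH Family}
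Our main result matches the oblivious query time and space.

\begin{theorem}\label{thm:lsh}
Suppose that points of $\cM$ are described by $\wO(d)$ bits and that $\cM$ has an LSH family with exponent $\rho$. There is a $\delta$-adversarially robust algorithm for $Q$ queries of $(c,r)$-ANN with worst-case query time $\wO(d+n^\rho)$ and an index of size $\wO(n^{1+\rho})$. Its total space, including the dataset and all hash functions, is $\wO(n^{1+\rho}+nd)$.

It also supports oblivious insertions and deletions in expected time $\wO(dn^\rho)$, in which case the space bounds hold in expectation.
\end{theorem}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Algorithm} & Query Time & Index\\\hline
Oblivious \citep{Chr17} & $d+n^\rho$ & $n^{1+\rho}$\\\hline
For-all \citep{AHKO26} & $dn^\rho$ & $d\,n^{1+\rho}$\\\hline
Fairness \citep{AHKO26} & $d\big(n^\rho+\frac{|B_S(q,cr)|}{|B_S(q,r)|+1}\big)$ & $n^{1+\rho}$\\\hline
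Bucketing \citep{AHKO26} & $dn^{1/(2-\rho)}$ & $\sqrt Q\,n^{2/(2-\rho)}$\\\hline
Concentric annuli \citep{AHKO26} & $dn^\beta$ & $\sqrt Q\,n^{1+\beta}$\\\hline
\citet{Feng25}, if $|B_S(q,cr)|\le\Delta$ & $\Delta\,dn^\rho$ & $\sqrt Q\,\Delta\,n^{1+\rho}$\\\hline
\textbf{Theorem~\ref{thm:lsh}} & $d+n^\rho$ & $n^{1+\rho}$\\\hline
\end{tabular}
\caption{ANN from an LSH family, up to $\wO$ factors. All rows but the first are robust.}
\end{table}

\paragraph{Data-Dependent Exponents in $\ell_p$ Spaces}
In Hamming and Euclidean space, hashing that adapts to the dataset beats every fixed LSH family \citep{AR15}. We obtain a robust version of the full trade-off of \citet{ALRW17}, including its additive dependence on $d$.

\begin{theorem}\label{thm:lp}
Fix $p\in[1,2]$, $c>1$, $\xi>0$, and $\rho_q,\rho_u\ge0$ with
\begin{equation}\label{eq:tradeoff}
c^p\sqrt{\rho_q}+(c^p-1)\sqrt{\rho_u}\ \ge\ \sqrt{2c^p-1}.
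\end{equation}
There is a $\delta$-adversarially robust algorithm for $Q$ queries of $(c,r)$-ANN in $(\RR^d,\ell_p)$ with worst-case query time $\wO(d+n^{\rho_q+\xi})$, index $\wO(n^{1+\rho_u+\xi})$, total space $\wO(n^{1+\rho_u+\xi}+nd)$, and polynomial preprocessing time. In particular, one may take $\rho_q=\rho_u=\frac1{2c^p-1}$.
\end{theorem}

The case $p=1$ includes Hamming space. For $c=10$, the exponent there drops from $\beta=1/3$ to $1/19+\xi$, and the factor $\sqrt Q$ disappears.

\paragraph{A Black-Box Reduction}
With a somewhat worse dependence on $d$, the method applies to any oblivious Euclidean data structure.

\begin{theorem}\label{thm:blackbox}
Fix $p\in[1,2]$, $1<C<c^{p/2}$, $\rho_q\in[0,1]$ and $\rho_u\ge0$. Suppose that oblivious $(C,1)$-ANN on $N$ points of $(\RR^k,\ell_2)$ can be solved with space $N^{1+\rho_u}$ and query time $N^{\rho_q}$, up to factors polynomial in $k$ and $\log N$. Then $(c,r)$-ANN in $(\RR^d,\ell_p)$ has a $\delta$-adversarially robust algorithm with query time $\wO(d+d^{1-\rho_q}n^{\rho_q})$, index $\wO(n^{1+\rho_u})$, and total space $\wO(n^{1+\rho_u}+nd)$.
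\end{theorem}

A robust algorithm is in particular an oblivious one. So in Euclidean space the two problems have the same exponents of $n$, up to an arbitrarily small change in $c$, whatever those exponents turn out to be.

\begin{remark}[What Must Stay Secret]
Our guarantee is not a for-all guarantee. The adversary may see the scouts, the coins of past queries and the running times, but it must not see the reporters or one stored sketch of the dataset.
\end{remark}

\section{Related Work}\label{sec:related}
Differential privacy makes estimation algorithms robust with $\wO(\sqrt Q)$ copies \citep{HKMMS22}, while some search problems are provably harder against an adaptive adversary \citep{BKM22}. \citet{Feng25} extended the privacy approach to ANN on datasets with sparse neighborhoods. They asked whether search is possible with fewer than $\min\{d,Q\}$ copies.

Keeping $\wO(d)$ copies and sampling a few for each query is the method of \citet{CN20,CN24}, and it is how we use our scouts. It was also applied to clustering \citep{BDF24} and to furthest neighbor search \citep{BGG26}. With it, total space close to $nd$ was already available in Euclidean space, but with the larger query exponent of the linear-space end of \eqref{eq:tradeoff} \citep{CN24}.

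Several other ingredients are borrowed. \citet{BEO22} split inputs into sparse and dense ones to obtain robust streaming algorithms. \citet{BIW19} subsample LSH tables to save space in kernel density estimation. Building tables on short sketches follows \citet{DKT17} and \citet{Chr17}, and our sketches for $\ell_p$ are random Fourier features \citep{RR07}. The tree in Appendix~\ref{app:tree} is a variant of those of \citet{AR15} and \citet{ALRW17}. We analyze it in full because we need it to reach \emph{each} near point and to survive pruning.

\subsection{Comparison with \texorpdfstring{\citet{AHKO26}}{Andoni et al. (2026)}}
\begin{description}
\item[Methodology] They observed that fair sampling \citep{AHMPS22} hides the stored randomness, and they used concentric annuli to find a radius at which it is fast. We use both ideas in Section~\ref{sec:select}, with $\log n$ very thin annuli. We do not use differential privacy.
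\item[Assumptions] The adversary is the same, and neither result restricts the dataset. We use that a query has $\wO(d)$ bits, or can be rounded to such a query, as do their for-all algorithms. We do not need the LSH family to be monotone.
\item[Performance] Their annuli are traversed by hashing, so each annulus shrinks the approximation factor available to LSH. Ours are traversed inside a short list that has already been retrieved, and they do not affect the exponent.
\end{description}

\section{Preliminaries}\label{sec:prelim}
\paragraph{The Adversarial Robustness Model}
The adversary chooses $S$, and the algorithm then preprocesses it using private coins. In each of $Q$ rounds, the adversary chooses a query based on the earlier answers, and the algorithm answers it, possibly using fresh coins. The algorithm is \emph{$\delta$-adversarially robust} if, against every adversary, all answers are correct with probability at least $1-\delta$. Updates are \emph{oblivious} if they and their timing are fixed in advance; $n$ then bounds the size of the dataset. We assume $n\ge2$ and $\delta\le1/2$, and we fix an order on $S$.

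\paragraph{LSH and the Cost Model}
An LSH family is a distribution over functions $h$ on $\cM$ for which $\Pr[h(x)=h(y)]$ is at least $p_1$ if $\|x-y\|\le r$, and at most $p_2<p_1$ if $\|x-y\|>cr$. Its exponent is $\rho=\log(1/p_1)/\log(1/p_2)$. Computing a distance costs $\wO(d)$, and so does sampling, storing or evaluating a hash function. Hash values take $O(1)$ words. In $\RR^d$, a word holds a real number, and we allow real arithmetic, rounding, trigonometric functions, and Gaussian and stable random variables at unit cost.

\paragraph{Sketches}
It is convenient to generalize LSH slightly.

\begin{definition}[Similarity Family]
A \emph{similarity family} is a distribution over hash functions $g$ on $\cM$, together with a constant-time function $\simi$ with values in $[-1,1]$. We require that $\kappa(x,y):=\EE_g[\simi(g(x),g(y))]$ be at least $\kappa_1$ if $\|x-y\|\le r$, and at most $\kappa_2<\kappa_1$ if $\|x-y\|>cr$.
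\end{definition}

An LSH family is the case where $\simi$ tests equality. Fix a \emph{slack} $0<\eps\le(\kappa_1-\kappa_2)/4$. In all our applications $1/\eps=\wO(1)$. Let
\[
N(q)=\{x\in S:\kappa(q,x)\ge\kappa_1-\eps\},\qquad\text{so that}\qquad B_S(q,r)\subseteq N(q)\subseteq B_S(q,cr).
\]
Throughout the paper,
\[
\delta_0=\frac{\delta}{10Q},\qquad J=\lceil\log_2n\rceil,\qquad \eta=\frac{\eps}{4J+2},\qquad K=\Big\lceil\frac2{\eta^{2}}\ln\frac{2n}{\delta_0}\Big\rceil=\wO(1).
\]
A \emph{sketch map} $\sigma=(g_1,\dots,g_K)$ consists of $K$ independent members of the family. The sketches $\sigma(x)$ and $\sigma(y)$ determine the estimate
\[
\kappa_\sigma(x,y)=\frac1K\sum_{i=1}^K\simi(g_i(x),g_i(y)).
\]
We call $\sigma$ \emph{accurate} for $q$ if $|\kappa_\sigma(q,x)-\kappa(q,x)|\le\eta$ for all $x\in S$. By Hoeffding's inequality, a random $\sigma$ is accurate for a fixed $q$ with probability at least $1-\delta_0$.

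A point $x$ is \emph{$\sigma$-near} to $q$ if $\kappa_\sigma(q,x)\ge\kappa_1-2\eps$, and \emph{$\sigma$-far} if $\kappa_\sigma(q,x)\le\kappa_2+\eps$. If $\sigma$ is accurate for $q$, then every point of $N(q)$ is $\sigma$-near, and every point of $S$ that is not $\sigma$-far lies in $B_S(q,cr)$.

\section{Canonical Selection via Thin Annuli}\label{sec:select}
Suppose that we hold a list $Z$ with $N(q)\subseteq Z\subseteq S$, and we want an answer that does not depend on $Z$. Returning the nearest point, if it lies within distance $r$, would do. But that takes time $d|Z|$, and we can only afford $\wO(d+|Z|)$. A stored sketch is fast enough, but an answer based on it would leak the sketch. We therefore let a fresh sketch decide the answer, and use the stored sketch only to skip points that cannot matter.

The fresh coins $\omega$ consist of a sketch map $\tau$ and independent sets $V_0,\dots,V_J$. The set $V_j$ contains each point of $S$ independently with probability $2^{-j}$. Put
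\[
\theta_j=\kappa_1-(4j+1)\eta,\qquad A_j=\{x\in S:\kappa_\tau(q,x)\ge\theta_j\}\quad(0\le j\le J),\qquad A_{J+1}=S.
\]
Define $\textsc{Ideal}(q,\omega)$ to be the first point of $A_j\cap V_j$, for the largest $j\le J$ such that this set is nonempty. If there is no such $j$, it is $\perp$.

Algorithm~\ref{alg:select} computes this value. It uses a stored sketch map $\sigma$, the stored sketches of all points, and the cap $w=\lceil12\ln((J+1)/\delta_0)\rceil$.

\begin{algorithm}[h]
\caption{$\textsc{Select}(q,Z)$}\label{alg:select}
\begin{algorithmic}[1]
\State Draw fresh coins $\omega$, sampling membership in the sets $V_j$ only for points of $Z$.
\For{$j=J,J-1,\dots,0$}
\State $W_j\gets\{x\in Z\cap V_j:\kappa_\sigma(q,x)\ge\theta_j-2\eta\}$
\If{$|W_j|>w$} \Return $\perp$\EndIf
\If{some $x\in W_j$ has $\kappa_\tau(q,x)\ge\theta_j$} \Return the first such $x$\EndIf
\EndFor
\State \Return $\perp$
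\end{algorithmic}
\end{algorithm}

It evaluates $\tau$ on at most $(J+1)w+1$ points, so it always runs in time $\wO(d+|Z|)$.

Call $\omega$ \emph{regular} for $q$ if $\tau$ is accurate for $q$ and, for each $0\le j\le J$,
\begin{equation}\label{eq:regular}
|A_{j+1}\cap V_j|\le w,\qquad\text{or}\qquad j<J\ \text{ and }\ A_{j+1}\cap V_{j+1}\ne\emptyset.
\end{equation}

\begin{lemma}\label{lem:select}
Fix a query $q$.
\begin{enumerate}
\item The coins $\omega$ are regular with probability at least $1-2\delta_0$.
\item If $\omega$ is regular, then $\textsc{Ideal}(q,\omega)$ is a correct answer to $q$.
\item If $\omega$ is regular, $\sigma$ is accurate and $Z\supseteq N(q)$, then $\textsc{Select}(q,Z)=\textsc{Ideal}(q,\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix $\tau$ and $j$, and let $\mu=2^{-j}|A_{j+1}|$. If $\mu\le w/6$, a Chernoff bound gives $\Pr[|A_{j+1}\cap V_j|>w]\le2^{-w}$. This case includes $j=J$, where $\mu\le1$. If $\mu>w/6$, then $\Pr[A_{j+1}\cap V_{j+1}=\emptyset]\le e^{-\mu/2}\le e^{-w/12}$. In both cases \eqref{eq:regular} fails with probability at most $\delta_0/(J+1)$. Sum over $j$, and add $\delta_0$ for the accuracy of $\tau$.

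(2) Since $\tau$ is accurate and $\theta_J-\eta=\kappa_1-\eps$, we have
\[
B_S(q,r)\subseteq A_0\subseteq\dots\subseteq A_J\subseteq N(q).
\]
So any returned point is correct. Since $V_0=S$, the answer is $\perp$ only if $B_S(q,r)=\emptyset$.

(3) The estimates $\kappa_\sigma(q,x)$ and $\kappa_\tau(q,x)$ differ by at most $2\eta$. Moreover $A_j\subseteq N(q)\subseteq Z$, and $\theta_{j+1}=\theta_j-4\eta$ for $j<J$. Hence
\[
A_j\cap V_j\ \subseteq\ W_j\ \subseteq\ A_{j+1}\cap V_j\qquad(0\le j\le J).
\]
Suppose that the loop reaches $j$ and that $A_i\cap V_i=\emptyset$ for all $j<i\le J$. By \eqref{eq:regular} and the right inclusion, $|W_j|\le w$. By the left inclusion, the algorithm returns the first point of $A_j\cap V_j$ if there is one, and otherwise continues. The claim follows by downward induction on $j$.
\end{proof}

\section{Robust Searching via Scouts and Reporters}\label{sec:reduction}
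A \emph{scout} is a data structure that answers a query with a point of $S$ or with $\perp$. A \emph{reporter} answers with a list of points of $S$. Both are built at random and are deterministic afterwards.

\begin{definition}[$\gamma$-Pair]
A query $q$ is \emph{sparse} if, for each $x\in N(q)$, a random reporter lists $x$ with probability at least $1/2$. Otherwise $q$ is \emph{dense}. The two constructions form a \emph{$\gamma$-pair} if, for every dense $q$, a random scout returns a point of $B_S(q,cr)$ with probability at least $\gamma$.
\end{definition}

Being dense depends on the distribution of the reporter, not on any sampled copy. Suppose that there are at most $e^D$ dense queries. If queries have $\wO(d)$ bits, we may take $D=\wO(d)$.

\begin{algorithm}[h]
\caption{Robust ANN from a $\gamma$-pair}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{Initialize}{$S$}
\State Build $m=\lceil8\gamma^{-1}(D+\ln(2/\delta))\rceil$ independent scouts.
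\State Build $t=\lceil\log_2(n/\delta_0)\rceil$ independent reporters.
\State Draw an independent sketch map $\sigma$, and store $\sigma(x)$ for all $x\in S$.
\EndProcedure
\Procedure{Query}{$q$}
\For{$\lceil2\gamma^{-1}\ln(1/\delta_0)\rceil$ iterations}
\State Run a uniformly random scout on $q$.
\If{it returns $x$ with $\|x-q\|\le cr$} \Return $x$\EndIf
\EndFor
\State $Z\gets$ the union of the lists of all $t$ reporters on $q$
\State \Return $\textsc{Select}(q,Z)$\label{line:select}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}
\begin{theorem}\label{thm:reduction}
Algorithm~\ref{alg:main} is $\delta$-adversarially robust, even if the adversary is shown the scouts after preprocessing and each round's fresh coins after that round.
\end{theorem}
\begin{proof}
Fix a dense query. By a Chernoff bound, fewer than $\gamma m/2$ scouts return a point of $B_S(q,cr)$ with probability at most $e^{-\gamma m/8}\le e^{-D}\delta/2$. So with probability at least $1-\delta/2$, every dense query is served by at least a $\gamma/2$ fraction of the scouts. Fix any scouts with this property, and fix the adversary's coins.

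Consider the \emph{ideal game}, in which line~\ref{line:select} returns $\textsc{Ideal}(q,\omega)$ instead. Run the real and ideal games with the same reporters, the same $\sigma$, and the same fresh coins in each round. Let $q_1,\dots,q_Q$ be the queries of the ideal game. That game's answers never use the reporters or $\sigma$. Hence $q_i$ is independent of the reporters, of $\sigma$, and of the fresh coins of round $i$.

Call round $i$ \emph{bad} if one of the following occurs.
\begin{enumerate}
\item $q_i$ is dense and all sampled scouts fail. This has probability at most $\delta_0$, since each trial succeeds with probability at least $\gamma/2$.
\item $q_i$ is sparse and some point of $N(q_i)$ is listed by no reporter. This has probability at most $n2^{-t}\le\delta_0$.
\item $\sigma$ is not accurate for $q_i$. This has probability at most $\delta_0$.
\item The coins $\omega$ of round $i$ are not regular for $q_i$. This has probability at most $2\delta_0$.
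\end{enumerate}
So some round is bad with probability at most $5Q\delta_0=\delta/2$.

Suppose that no round is bad. We show by induction that the two games have the same transcript and that all answers are correct. If they agree before round $i$, then both ask $q_i$ and sample the same scouts. If one of these scouts succeeds, both games return the same verified point. Otherwise $q_i$ is sparse, so $Z\supseteq N(q_i)$. By Lemma~\ref{lem:select}, both games then return $\textsc{Ideal}(q_i,\omega)$, which is correct.
\end{proof}

\begin{corollary}\label{cor:cost}
Let $U\ge n$. Suppose that whenever $d<n$ there is a $\gamma$-pair with $1/\gamma=\wO(1)$ and $D=\wO(d)$ such that:
\begin{itemize}
\item scouts and reporters have worst-case query time $T^*$;
\item a reporter has expected index $\wO(U)$, and a scout has expected index $\wO(1+U/d)$;
\item each of them uses one sketch map.
\end{itemize}
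Then, for every $d$, there is a $\delta$-adversarially robust algorithm with worst-case query time $\wO(d+T^*)$, index $\wO(U)$ and total space $\wO(U+nd)$.
\end{corollary}
\begin{proof}
Let $d<n$. A query runs $\wO(1)$ scouts and reporters, and $|Z|\le tT^*$, which gives the time bound. There are $m=\wO(d)$ scouts, so the expected index is $\wO(U)$. The sketch maps take space $\wO(d^2)\le\wO(nd)$. Repeat the preprocessing until the index is at most twice its expectation. This conditions on an event of probability at least $1/2$, so it at most doubles the failure probability, and we compensate by starting from $\delta/2$.

If $d\ge n$, let the reporter list all of $S$. Then no query is dense, so we omit the scouts. The query time is $\wO(d+n)=\wO(d)$ and the index is $\wO(n)$.
\end{proof}

Since the time bound holds in every execution, the algorithm can wait for it before answering. Running times then reveal nothing.

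\section{Scouts and Reporters via Subsampling}\label{sec:pairs}
\subsection{Filter Trees}
A \emph{filter tree} for a sketch map $\sigma$ is a rooted tree of depth $\wO(1)$. Each node other than the root carries a test on $\sigma(q)$, which takes $\wO(1)$ space and time. Each leaf stores some points of $S$, and a pair of a leaf and one of its points is an \emph{entry}.

A query enters the root. On entering a node, it evaluates the tests of all children and enters those that it passes. It \emph{reaches} the entries of the leaves that it enters. Its \emph{overhead} is the number of tests evaluated plus the number of reached entries that are $\sigma$-far.

\begin{definition}
Let $T\ge1$. A random filter tree is \emph{$(U,T)$-good} if, for every fixed $\sigma$ and $q$, each $\sigma$-near point is reached with probability at least $0.95$, the expected overhead is at most $T$, and the expected number of entries is at most $U$.
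\end{definition}

The definition places no bound on the number of reached entries that are not $\sigma$-far. The next lemma shows that none is needed.

\begin{lemma}[Dichotomy]\label{lem:dichotomy}
A $(U,T)$-good filter tree yields a $\frac1{20}$-pair with worst-case query time $\wO(d+T)$. The reporter has expected index $\wO(1+U)$, and the scout has expected index $\wO(1+U/d)$.
\end{lemma}
\begin{proof}
Each structure draws its own $\sigma$ and its own tree. The reporter keeps every entry. The scout keeps each entry independently with probability $1/d$, along with the sketch of its point. Both delete all non-root nodes with no kept entry in their subtree. This never increases the overhead, and it leaves $\wO(1)$ words for each kept entry.

The reporter traverses its tree for at most $20T+d$ steps, where a step is a test or an entry, and lists the points that it has seen. The scout returns the first entry that it sees that is not $\sigma$-far. It returns $\perp$ if it finds none, or if its overhead exceeds $20T$. The time and space bounds follow.

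Fix $q$. In the tree before any deletions, let $Y$ be the overhead and let $X$ be the number of reached entries that are not $\sigma$-far. Let $E$ be the event that $\sigma$ is accurate and $Y\le20T$. By Markov's inequality, $\Pr[E]\ge1-\delta_0-0.05\ge0.9$.

Suppose that $\Pr[X>d]<0.2$, and let $x\in N(q)$. The reporter lists $x$ unless $E$ fails, or $X>d$, or $x$ is $\sigma$-near but not reached. These events have total probability at most $0.1+0.2+0.05<1/2$. So $q$ is sparse.

A dense query therefore has $\Pr[X>d]\ge0.2$, and so $\Pr[E\text{ and }X>d]\ge0.1$. Given any such $\sigma$ and tree, the scout keeps one of these $X$ entries with probability at least $1-(1-1/d)^d\ge1/2$. It then returns a point that is not $\sigma$-far. Since $\sigma$ is accurate, this point lies in $B_S(q,cr)$.
\end{proof}

\subsection{LSH Families}
\begin{proof}[Proof of Theorem~\ref{thm:lsh}]
Use the LSH family as the similarity family, with $\kappa_1=p_1$ and $\kappa_2=p_2$. Set
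\[
k=\Big\lceil\frac{\ln n}{\ln(1/p_2)}\Big\rceil,\qquad \eps=\min\Big\{\frac{p_1-p_2}4,\frac{p_2}{4k}\Big\},\qquad L=\lceil6p_1^{-k}\rceil.
\]
Since $\ln(1/p_2)\ge p_1-p_2$, both $k$ and $1/\eps$ are $\wO(1)$. Also $p_1^{-k}\le n^\rho/p_1$, so $L=\wO(n^\rho)$.

Draw independent uniform tuples $I_1,\dots,I_L\in[K]^k$. Table $\ell$ groups the points by their key, which is the restriction of their sketch to $I_\ell$. Store each table as a balanced binary search tree with one leaf for each key, and join the $L$ trees under a root. This is a filter tree. A test compares the query's key with a stored key, and a query evaluates $O(L\log n)$ tests. There are $nL$ entries.

Given $\sigma$, a point $x$ has the same key as $q$ in a given table with probability $\kappa_\sigma(q,x)^k$. For a $\sigma$-near point this is at least $p_1^k(1-\frac1{2k})^k\ge p_1^k/2$, so the point is missed with probability at most $e^{-3}<0.05$. For a $\sigma$-far point it is at most $p_2^k(1+\frac1{4k})^k\le2/n$, so at most $2L$ such entries are reached in expectation. The tree is thus $(nL,O(L\log n))$-good. Lemma~\ref{lem:dichotomy} and Corollary~\ref{cor:cost} give the static bounds.

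For oblivious updates, skip the repetition in Corollary~\ref{cor:cost}. If $d\ge n$, an update only changes one stored sketch, so let $d<n$. The sketch maps and tuples do not depend on the data, and we store all of them. The tuples take space $\wO(mL)\le\wO(nL)$.

A new point is sketched and inserted into all tables of all reporters. It is also inserted into each of the $mL$ scout tables independently with probability $1/d$. By sampling the gaps between chosen tables, we touch only $mL/d=\wO(L)$ of them in expectation, at cost $\wO(d)$ each. A deletion follows pointers to the point's entries. The expected update time is $\wO(dn^\rho)$.

The dataset $S_i$ of round $i$ is fixed in advance, so in that round the tables are distributed as if built on $S_i$. The shapes of the search trees enter the analysis only through the bound of $O(L\log n)$ tests. The proof of Theorem~\ref{thm:reduction} now applies with a union bound over the pairs $(i,q)$, which adds $\ln Q$ to $D$.
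\end{proof}

\subsection{\texorpdfstring{$\ell_p$}{lp} Spaces}
We first move to Euclidean sketches.

\begin{lemma}\label{lem:fourier}
Fix $p\in[1,2]$ and $1<C<c^{p/2}$. After rounding the queries, $(c,r)$-ANN in $(\RR^d,\ell_p)$ reduces to an instance with $D=\wO(d)$ that has a similarity family of the following kind. The slack $\eps$ is constant. After scaling, the sketches are vectors of constant norm in $\RR^{2K}$, with $\sigma$-near points at Euclidean distance at most $1$ from $\sigma(q)$ and $\sigma$-far points at distance greater than $C$.
\end{lemma}
\begin{proof}
Choose a constant $\chi>0$ such that $c'=(c-\chi)/(1+\chi)$ satisfies $(c')^p>C^2$, and let $r'=(1+\chi)r$. Round each coordinate of the query to a multiple of $\chi r/d$. This moves the query by at most $\chi r$, so it suffices to solve $(c',r')$-ANN for the rounded query. A dense query has $N(q)\ne\emptyset$, so it lies within distance $cr$ of $S$. At most $n(2cd/\chi+1)^d$ grid points do so, and hence $D=\wO(d)$.

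Let $z\in\RR^d$ have independent symmetric $p$-stable coordinates, normalized so that $\EE\cos\ip zv=\exp(-\|v\|_p^p)$. For a constant $a>0$, put
\[
g(x)=(\cos\phi(x),\sin\phi(x)),\qquad\text{where }\phi(x)=a^{1/p}\ip zx/r',
\]
and let $\simi$ be the inner product. Then $\kappa(x,y)=\exp(-a\|x-y\|_p^p/(r')^p)$. Take $\kappa_1=e^{-a}$, $\kappa_2=e^{-a(c')^p}$ and $\eps=a^2$, which is a valid slack for small $a$.

We have $\|\sigma(x)-\sigma(q)\|_2^2=2K(1-\kappa_\sigma(q,x))$. Divide all sketches by $\sqrt{2K(1-\kappa_1+2\eps)}$. Their norm is now constant, $\sigma$-near points are at distance at most $1$, and $\sigma$-far points are at squared distance at least
\[
\frac{1-\kappa_2-\eps}{1-\kappa_1+2\eps}.
\]
This tends to $(c')^p>C^2$ as $a\to0$, so a small constant $a$ works.
\end{proof}

The next lemma is proved in Appendix~\ref{app:tree}.

\begin{lemma}\label{lem:tree}
Fix constants $C>1$, $\alpha\in(0,1-C^{-2})$ and $b,R_0,\xi>0$, and let
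\begin{equation}\label{eq:exponents}
\rho_q=\frac{(1-\alpha b)^2}{1-\alpha^2},\qquad \rho_u=\frac{(b-\alpha)^2}{1-\alpha^2}.
\end{equation}
For any $n$ vectors of norm at most $R_0$ in $\RR^{2K}$, one can sample in polynomial time a filter tree with $O(n^{1+\rho_u+\xi})$ expected entries, such that for every fixed query vector $y$:
\begin{enumerate}
\item each $x$ with $\|x-y\|_2\le1$ is reached with probability at least $0.95$;
\item the expected number of tests and of reached entries with $\|x-y\|_2\ge C$ is $O(n^{\rho_q+\xi})$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
By decreasing the exponents, we may assume equality in \eqref{eq:tradeoff}. With $\alpha_*=1-c^{-p}$, that equality reads $\sqrt{\rho_q}+\alpha_*\sqrt{\rho_u}=\sqrt{1-\alpha_*^2}$. Hence \eqref{eq:exponents} holds for $\alpha=\alpha_*$ and $b=\alpha_*+\sqrt{(1-\alpha_*^2)\rho_u}$.

Keep this $b$, and choose $\alpha<\alpha_*$ so close to $\alpha_*$ that the values in \eqref{eq:exponents} change by at most $\xi/2$. Then choose $C<c^{p/2}$ with $\alpha<1-C^{-2}$. Lemma~\ref{lem:fourier}, followed by Lemma~\ref{lem:tree} with $\xi/2$, gives an $(O(n^{1+\rho_u+\xi}),O(n^{\rho_q+\xi}))$-good filter tree. Apply Lemma~\ref{lem:dichotomy} and Corollary~\ref{cor:cost}.
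\end{proof}

\section{Black-Box Robustness via Bucketing}\label{sec:blackbox}
A black box returns a single point, and that point need not be the one that we wish to list. To isolate the near points, we split the dataset into random blocks.

\begin{proof}[Proof of Theorem~\ref{thm:blackbox}]
Use Lemma~\ref{lem:fourier} and assume $d<n$. Pad $S$ with duplicates, treated as distinct points, so that $n=2^J$. Let $s$ be the largest power of two with $s\le d$. A \emph{level} is an integer $j\ge0$ with $2^j<n/s$.

We run the oblivious structure on sets of sketches. By truncation and repetition, we may assume that its bounds hold in the worst case and that it errs with probability at most $1/(10J)$. We discard any answer that is $\sigma$-far, and say that the structure \emph{fires} if an answer remains. On a set with a $\sigma$-near point, it fires with probability at least $1-1/(10J)$.

The scout draws $\sigma$, a uniform level $j$, and a uniform subset of $S$ of size $2^j$. It builds the oblivious structure on that subset and returns its answer.

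The reporter draws $\sigma$ and orders $S$ at random. For each level $j$, it cuts the order into consecutive blocks of size $2^j$ and builds a structure on each block. On a query, it starts a walk at each of the $s$ consecutive blocks of size $n/s$. A walk moves to the left half of its block if that half fires, and to the right half otherwise. The reporter lists the $s$ points at which the walks end.

The scout has index $\wO((n/s)^{1+\rho_u})\le\wO(n^{1+\rho_u}/d)$, and the reporter has index $\wO(n^{1+\rho_u})$. Both run in time $\wO(d+s(n/s)^{\rho_q})$. By Corollary~\ref{cor:cost}, it remains to show that they form a $\frac1{20J^2}$-pair.

Fix $q$. Let $\pi_j$ be the probability that $\sigma$ is accurate and the structure on a uniform subset of size $2^j$ fires. If $\pi_j\ge1/(20J)$ for some level $j$, the scout succeeds with probability at least $1/(20J^2)$.

Otherwise, let $x\in N(q)$. The reporter lists $x$ if, at every level, the block of $x$ fires and its sibling does not. The sibling at level $j$ is a uniform subset of $S\setminus\{x\}$ of size $2^j$. A uniform subset of $S$ of that size avoids $x$ with probability at least $1/2$. So the probability that $\sigma$ is accurate and this sibling fires is at most $2\pi_j$. In total, $x$ is missed with probability at most
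\[
\delta_0+J\cdot\frac1{10J}+J\cdot\frac2{20J}<\frac12.
\]
Thus $q$ is sparse.
\end{proof}

\section{Conclusion}
Against adaptive queries, LSH keeps its oblivious query time and space up to polylogarithmic factors. Data-dependent hashing keeps its exponents as well. Some questions remain open. Can the same bounds be achieved when the \emph{updates} are adaptive? Our union bound over the scouts requires the dataset to be independent of them. Can they be achieved with no secret state at all? Finally, the preprocessing in Theorem~\ref{thm:lp} is polynomial, but we have not shown that it matches the oblivious bound.

\appendix
\section{Proof of Lemma~\ref{lem:tree}}\label{app:tree}
As in \citet{AR15} and \citet{ALRW17}, we alternate between cutting out dense spherical caps and applying Gaussian filters. All norms in this appendix are Euclidean. Call $x$ \emph{near} if $\|x-y\|\le1$, and \emph{far} if $\|x-y\|\ge C$.

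\paragraph{Constants}
Let $f=(1+b^2-2\alpha b)/(1-\alpha^2)$, so that $\rho_q=f-b^2$ and $\rho_u=f-1$. Choose the following, in order:
\begin{itemize}
\item $\nu\in(0,1)$ with $\nu(2+b^2)\le\xi/2$, and $\mu=\nu^2/2$;
\item $0<\zeta\le\mu^2(C-1)/24$, so small that $r_1=1+2\zeta$ and $r_2=C-2\zeta$ satisfy $r_1^2\le(1-\alpha)r_2^2$;
\item $G=\lceil R_0/\zeta\rceil$, and an integer $H\ge2(G+f+1)/\xi$.
\end{itemize}
Put $M=n^{1/H}$, $\Lambda=\sqrt{2\ln M}$ and $F=\lceil M^{f+\nu}\rceil$. We may assume that $n$ exceeds any given constant, since otherwise a single leaf suffices.

\subsection{Gaussian Filters}
Let $u,v$ be unit vectors, and draw $F$ independent standard Gaussian vectors $z$. Say that $z$ \emph{keeps} $u$ if $\ip zu\ge\Lambda$, and \emph{admits} $v$ if $\ip zv\ge b\Lambda$.

\begin{lemma}\label{lem:filters}
For large enough $M$, the following hold.
\begin{enumerate}
\item In expectation, at most $2M^{\rho_u+\nu}$ of the vectors keep $u$, and at most $2M^{\rho_q+\nu}$ admit $v$.
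\item If $\ip uv\ge\alpha$, then with probability at least $1/2$ some vector does both.
\item If $\ip uv\le\nu$, then in expectation at most $2M^{\rho_q-1+\xi/2}$ vectors do both.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from $F\le2M^{f+\nu}$ and the Gaussian tail bound $e^{-t^2/2}$.

For part 2, the probability that one vector does both is nondecreasing in $\ip uv$, by Slepian's inequality. At $\ip uv=\alpha$, the joint density of $(\ip zu,\ip zv)$ on $[\Lambda,\Lambda+1]\times[b\Lambda,b\Lambda+1]$ is at least $M^{-f}e^{-O(\Lambda)}\ge M^{-f-\nu}\ge1/F$. Finally, $1-(1-1/F)^F\ge1/2$.

For part 3, doing both implies $\ip z{u+bv}\ge(1+b^2)\Lambda$. Since $\|u+bv\|^2\le(1+b^2)(1+\nu)$, this has probability at most $M^{-(1+b^2)(1-\nu)}$. Multiply by $F$ and use $\nu(2+b^2)\le\xi/2$.
\end{proof}

\subsection{The Tree}
There are two kinds of nodes. Each has a point set $P$, a center $o$ and a level $\ell$. Write $\rad_o(x)=\zeta\lceil\|x-o\|/\zeta\rceil$. The root is a ball node with all the points, center $0$ and level $0$.

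\paragraph{Ball Nodes}
A ball node has one child for each pair $(R,R')$ of nonnegative multiples of $\zeta$ such that $|R-R'|\le r_1$ and some $x\in P$ has $\rad_o(x)=R$. The child is a shell node holding those points, with the same center and level. Its test is $\rad_o(y)=R'$.

\paragraph{Shell Nodes}
If $R+R'<r_2$, the node is a leaf that stores $P$. A query that enters such a leaf has no far point in it.

Otherwise $R,R'\ge(r_2-r_1)/2\ge(C-1)/4$. Let $\bar x$ and $\bar y$ be the unit vectors in the directions of $x-o$ and $y-o$. For $x\in P$ and a query $y$ that enters the node,
\[
\|R\bar x-R'\bar y\|^2=(R-R')^2+2RR'(1-\ip{\bar x}{\bar y}),
\]
and $\|R\bar x-R'\bar y\|$ is within $2\zeta$ of $\|x-y\|$. Put $\lambda=(r_2^2-(R-R')^2)/(2RR')>0$. Since $r_1^2\le(1-\alpha)r_2^2$, we get
\begin{equation}\label{eq:angles}
1-\ip{\bar x}{\bar y}\le(1-\alpha)\lambda\ \text{ if $x$ is near},\qquad 1-\ip{\bar x}{\bar y}\ge\lambda\ \text{ if $x$ is far}.
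\end{equation}
Call the shell \emph{tight} if $\lambda\ge1$, and \emph{wide} otherwise. If $\ell=H$, the node is a leaf that stores $P$. If $\ell<H$, we prepare it as follows.

\begin{itemize}
\item \emph{Tight shells.} Put $\tilde x=(\bar x/\sqrt\lambda,\sqrt{1-1/\lambda})$, and define $\tilde y$ likewise. These are unit vectors with $1-\ip{\tilde x}{\tilde y}=(1-\ip{\bar x}{\bar y})/\lambda$. By \eqref{eq:angles}, near points have $\ip{\tilde x}{\tilde y}\ge\alpha$, and far points have $\ip{\tilde x}{\tilde y}\le0$.

\item \emph{Wide shells.} Put $\tilde x=\bar x$ and $\tilde y=\bar y$. Near points again have $\ip{\tilde x}{\tilde y}\ge\alpha$. While there is a remaining point $x_0$ whose \emph{cap} $\{x:\ip{\bar x}{\bar x_0}\ge\mu\}$ contains at least $\mu|P|/M$ remaining points, remove those points. Here $|P|$ is the size before any removal. The removed points form a ball child with center $o+\mu R\bar x_0$, level $\ell$, and a test that always passes. There are at most $M/\mu$ such children.
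\end{itemize}

In both cases, we then draw $F$ fresh Gaussian vectors. Each vector $z$ gives a \emph{filter child}. This is a shell node with the same $o,R,R'$ and level $\ell+1$. It holds the remaining points $x$ for which $z$ keeps $\tilde x$, and its test is that $z$ admits $\tilde y$.

Every test takes $O(K)$ space and time.

\begin{lemma}\label{lem:caps}
\begin{enumerate}
\item After the caps of a wide shell are removed, for every unit vector $u$, at most $|P|/M$ remaining points have $\ip{\bar x}u\ge\nu$.
\item Every path from the root passes through at most $G$ caps.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that the set $P'$ of such points is larger. The mean of their directions has norm at least $\nu$, so the average of $\ip{\bar x}{\bar x_0}$ over $x,x_0\in P'$ is at least $\nu^2=2\mu$. Some $x_0\in P'$ therefore has $\ip{\bar x}{\bar x_0}\ge\mu$ for at least $\mu|P'|$ points $x\in P'$. Its cap could still be removed, a contradiction.

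(2) A point of a cap has $\|R\bar x-\mu R\bar x_0\|\le R\sqrt{1-\mu^2}$. So its rounded radius about the new center is at most $R(1-\mu^2/2)+2\zeta$. This is at most $R-\zeta$, because $R\ge(C-1)/4$ and $\zeta\le\mu^2(C-1)/24$. The first radius on any path is at most $G\zeta$.
\end{proof}

The tree thus has constant depth. A ball node has $O(1)$ children and a shell node has $O(M^{f+1})$, so the tree can be built in polynomial time.

\subsection{Analysis}
\paragraph{Reaching a Near Point}
Let $x$ be near, and suppose that $y$ enters a node that holds $x$. At a ball node, $y$ enters a child that holds $x$, because $|\rad_o(x)-\rad_o(y)|\le r_1$. The same is true at a shell where $x$ is removed in a cap. At any other internal shell, it is true with probability at least $1/2$, by Lemma~\ref{lem:filters}. This last case occurs at most $H$ times on a path, so $x$ is reached with probability at least $2^{-H}$.

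Joining $3\cdot2^H$ independent trees under a common root raises this probability above $0.95$. It changes the bounds below only by a constant factor.

\paragraph{Counting Tests and Entries}
A shell node has \emph{type} $(\ell,g)$ if it has level $\ell$ and its path passes through $g$ caps. Suppose that nonnegative numbers $a(\ell,g)$, taken to be zero at negative indices, satisfy
\[
a(\ell,g)\le A\,a(\ell,g-1)+B\,a(\ell-1,g)\qquad\text{for }(\ell,g)\ne(0,0).
\]
By induction, for $\ell\le H$ and $g\le G$,
\begin{equation}\label{eq:recurrence}
a(\ell,g)\le\binom{\ell+g}{g}A^gB^\ell a(0,0)=O\big(A^gB^\ell a(0,0)\big).
\end{equation}
We apply this three times. The Gaussian vectors of a node are independent of everything above it, so Lemma~\ref{lem:filters} applies conditionally at each node.

First, let $a(\ell,g)$ be the expected number of shells of that type that hold a fixed point $x$. The point goes to at most one cap of each shell, so we may take $A=O(1)$, $B=2M^{\rho_u+\nu}$ and $a(0,0)=O(1)$. The expected number of entries is therefore $O(n^{1+\rho_u+\nu})$.

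Second, let $a(\ell,g)$ be the expected number of shells of that type that $y$ enters. We may take $A=O(M)$, $B=2M^{\rho_q+\nu}$ and $a(0,0)=O(1)$. Each entered shell accounts for $O(M^{f+1})$ tests, including the tests below its ball children. The expected number of tests is therefore
\[
O\big(M^{G+f+1}n^{\rho_q+\nu}\big)=O(n^{\rho_q+\xi}).
\]

Third, we count far entries. Give a wide shell the \emph{weight} $|P|$, and give every other shell a weight equal to its number of far points. Let $a(\ell,g)$ be the expected total weight of the entered shells of that type. The entered children of a ball node hold disjoint sets, and so do the caps of a wide shell. Hence $a(0,0)\le n$, and we may take $A=1$.

To find $B$, note that filter children are tight or wide together with their parent. At a tight shell, each far point lies in at most $2M^{\rho_q-1+\xi/2}$ entered children in expectation, by Lemma~\ref{lem:filters}. At a wide shell, the same bound holds for each remaining point with $\ip{\bar x}{\bar y}<\nu$. By Lemma~\ref{lem:caps}, there are at most $|P|/M$ other remaining points, and each lies in at most $2M^{\rho_q+\nu}$ entered children in expectation. So we may take $B=4M^{\rho_q-1+\xi/2}$.

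Far entries are reached only in leaves of level $H$, and the weight of such a leaf bounds their number. By \eqref{eq:recurrence}, their expected number is
\[
O\big(n\cdot M^{H(\rho_q-1+\xi/2)}\big)=O(n^{\rho_q+\xi/2}).
\]
This completes the proof of Lemma~\ref{lem:tree}.\qed

\end{document}
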